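\documentclass[letterpaper]{amsart}
\usepackage[hmarginratio=1:1]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\HH{\mathbb{H}}
\def\ii{\mathrm{i}}
\def\eps{\varepsilon}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\def\Tr{\operatorname{Tr}}

\title{GOE Statistics for L\'evy Matrices up to the Mobility Edge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove complete eigenvector delocalization and GOE local statistics in the entire delocalized phase of $\alpha$-stable L\'evy matrices, for every $\alpha\in(0,2)$. If $\alpha\in[1,2)$, this phase is the whole real line. If $\alpha\in(0,1)$, it is an interval $(-E_\alpha,E_\alpha)$. Here $E_\alpha$ solves the mobility edge equation of Tarquini, Biroli, and Tarzia, which we show has exactly one positive solution. At every energy outside this interval, the eigenvectors are localized in a weak sense.
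\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The bulk eigenvalues of a large real symmetric Wigner matrix have the local statistics of the Gaussian Orthogonal Ensemble (GOE), and its bulk eigenvectors are spread over all coordinates \cite{EY}. Finiteness of the $(2+\eps)$-th moment of the entries suffices for this \cite{Agg}. Cizeau and Bouchaud \cite{CB} asked what happens for \emph{L\'evy matrices}, whose entries have tails of index $\alpha\in(0,2)$ and hence infinite variance. The empirical spectral distribution of these matrices converges to a heavy-tailed law with a density $\varrho_\alpha$ \cite{BAG,BDG,BCC}. Revising \cite{CB}, Tarquini, Biroli, and Tarzia \cite{TBT} made the following predictions on smaller scales.

\begin{description}
\item[A ($1\le\alpha<2$)] Complete delocalization and GOE statistics hold at every energy.
\item[B ($0<\alpha<1$)] An explicit equation $\lambda(E,\alpha)=1$ determines a \emph{mobility edge} $E_\alpha$. (i) For $|E|<E_\alpha$, complete delocalization and GOE statistics hold. (ii) For $|E|>E_\alpha$, eigenvectors are localized and the statistics are Poisson.
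\end{description}

Bordenave and Guionnet \cite{BG13,BG17} obtained the first bounds on the eigenvectors. Aggarwal, Lopatto, and Yau \cite{ALY} proved complete delocalization and GOE statistics in two regimes. The first is $\alpha\in(1,2)$ and $E\neq0$. The second is $|E|<c(\alpha)$, for an unspecified small $c(\alpha)$ and $\alpha$ outside a countable exceptional set; see also \cite{ALM}.

The transition was then studied by Aggarwal, Bordenave, and Lopatto \cite{ABL}. They call $E$ delocalized or localized according to whether the imaginary part of a diagonal resolvent entry at $E+\ii\eta$ stays positive or vanishes, when first $N\to\infty$ and then $\eta\to0$. In this sense, they proved delocalization where $\lambda>1$ and localization on the unbounded components of $\{\lambda<1\}$. They also proved that the mobility edge is unique when $\alpha$ is close to $0$ or to $1$. This notion of delocalization concerns averages over a positive fraction of the spectrum, so it does not control individual eigenvectors or local statistics. See \cite{LL} for related results on the Anderson model on random regular graphs.

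In this paper we prove predictions \textbf{A} and \textbf{B}(i) in full, including the uniqueness of the mobility edge for every $\alpha\in(0,1)$. We also prove localization, in the sense of \cite{ABL}, whenever $|E|\ge E_\alpha$. We do not prove Poisson statistics or complete localization there.

The proof in \cite{ALY} removes the small entries of the matrix, establishes a local law for the remainder on an intermediate scale, and concludes using Dyson Brownian motion and a comparison theorem. Only the local law restricts $\alpha$ and $E$, and we use the other steps as they stand. The obstacle is that the limiting resolvent entry is random, so it solves an infinite-dimensional equation. For $\alpha\le1$, stability of that equation was known only by perturbation around $E=0$ \cite{BG17}. Our argument has four steps.

1. We show that the equation has at most one solution with positive imaginary part, even at real energies. We couple two solutions, as in \cite{AB}, and compare them using the hyperbolic quantity from \cite{FHS,KLW}. A reversal symmetry, related to the flux conservation in \cite{AW}, forces equality in a triangle inequality.

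2. We deduce a local law on the scale $N^{\delta-1/2}$ from this uniqueness by compactness. No stability estimate is needed, since Dyson Brownian motion does not require a rate of convergence. The a priori bounds come from a small ball estimate for the signs of a few large entries.

3. We show that the delocalized phase is exactly $\{\lambda>1\}$. The linearization at exponent $\frac12$ behind this criterion goes back to \cite{AAT,TBT}. One inclusion gives a short new proof of a theorem of \cite{ABL}, and also covers $\alpha\ge1$. The other rests on a subadditivity property of square roots of Poisson kernels.

4. We prove that $\lambda$ is strictly decreasing in $|E|$, using ideas from Bondesson's theory of hyperbolically completely monotone densities \cite{Bon}.

Section \ref{s:results} states our results, and Section \ref{s:main} proves them assuming two theorems on the resolvent. The four steps above occupy Sections \ref{s:unique}, \ref{s:local}, \ref{s:phase}, and \ref{s:edge}.

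\section{Results}\label{s:results}

Fix $\alpha\in(0,2)$. Throughout, $a=\alpha/2$, $\HH$ is the open upper half plane, and $z=E+\ii\eta$. We work with the ensemble of \cite{ALY}.

\begin{definition}\label{d:levy}
Let $Z$ satisfy $\E e^{\ii tZ}=\exp(-\sigma^\alpha|t|^\alpha)$, where $\sigma^\alpha=\pi/(2\sin(\pi a)\Gamma(\alpha))$. Let $J$ be symmetric with finite variance, and possibly dependent on $Z$. Assume that $\mathfrak z=Z+J$ is symmetric and that $(1+t)^{\alpha}\,\P[|\mathfrak z|\ge t]$ is bounded above and below by positive constants for $t\ge0$. An \emph{$\alpha$-L\'evy matrix} $\mathbf H$ is an $N\times N$ symmetric matrix whose entries $\{H_{ij}\}_{i\le j}$ are independent copies of $N^{-1/\alpha}\mathfrak z$. We write $\mathbf G(z)=(\mathbf H-z)^{-1}$.
\end{definition}

The choice of $\sigma$ and the finite variance of $J$ give
\begin{equation}\label{tail}
\lim_{t\to\infty}t^\alpha\,\P[|\mathfrak z|\ge t]=1 .
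\end{equation}
For $s>0$, $z\in\overline\HH$, and $\Re w>0$, set
\[
\varphi_{s,z}(w)=\frac1{\Gamma(s)}\int_0^\infty k^{s-1}e^{\ii kz-\Gamma(1-a)k^aw}\,dk .
\]
For $z\in\HH$, let $y(z)$ be the solution of $y=\varphi_{a,z}(y)$ with positive real part. The Stieltjes transform of $\varrho_\alpha$ is $m_\alpha(z)=\ii\varphi_{1,z}(y(z))$; see \cite{BAG,BCC} and \cite[Section 2]{ALY}. The functions $y$ and $m_\alpha$ extend continuously to $\overline\HH$, and $\varrho_\alpha>0$ on $\R$ (Lemma \ref{l:y}).

For $\alpha<1$, following \cite{TBT,ABL}, define
\[
t_\alpha=\sin(\pi a),\qquad K_\alpha=a\,\Gamma(\tfrac12-a)^2,\qquad \ell(E)=\frac{\Gamma(\alpha)}{\pi}\varphi_{\alpha,E}(y(E)),
\]
and
\begin{equation}\label{lambda}
\lambda(E,\alpha)=K_\alpha\Big(t_\alpha\Re\ell(E)+\sqrt{t_\alpha^2(\Re\ell(E))^2+(1-t_\alpha^2)|\ell(E)|^2}\Big).
\end{equation}

\begin{definition}
Let $\mathbf M$ be a random symmetric matrix with eigenvalues $\lambda_1,\dots,\lambda_N$. For $F\in C_c^\infty(\R^k)$, set
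\[
\mathcal C_F(\mathbf M,E,\varrho)=\E\sum_{i_1,\dots,i_k\text{ distinct}}F\big(N\varrho(\lambda_{i_1}-E),\dots,N\varrho(\lambda_{i_k}-E)\big).
\]
Let $\mathbf W$ be a GOE matrix with off-diagonal variance $1/N$. We say that $\mathbf M$ has \emph{GOE statistics at $E$ with density $\varrho$} if $\mathcal C_F(\mathbf M,E,\varrho)-\mathcal C_F(\mathbf W,0,1/\pi)\to0$ for all $k$ and $F$.
\end{definition}

\begin{thm}\label{t:edge}
Let $\alpha\in(0,1)$. The function $E\mapsto\lambda(E,\alpha)$ is even, continuous, and strictly decreasing on $[0,\infty)$. It exceeds $1$ at $E=0$ and tends to $0$ at infinity. In particular, $\lambda(E,\alpha)=1$ has a unique positive solution $E_\alpha$.
\end{thm}

For $\alpha\in[1,2)$ we set $E_\alpha=\infty$. Our main result is the following.

\begin{thm}\label{t:main}
Let $\alpha\in(0,2)$, let $\mathbf H$ be an $\alpha$-L\'evy matrix, and let $K\subset(-E_\alpha,E_\alpha)$ be a compact interval.
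\begin{enumerate}
\item For all $\delta,D>0$ there is a constant $C$ such that, with probability at least $1-CN^{-D}$, every unit eigenvector $\mathbf u$ of $\mathbf H$ with eigenvalue in $K$ satisfies $\|\mathbf u\|_\infty\le N^{\delta-1/2}$.
\item For every $E\in K$, the matrix $\mathbf H$ has GOE statistics at $E$ with density $\varrho_\alpha(E)$.
\end{enumerate}
\end{thm}

From $E_\alpha$ onward, the eigenvectors near a given energy concentrate on a small common set of coordinates.

\begin{thm}\label{t:loc}
Let $\alpha\in(0,1)$, $|E|\ge E_\alpha$, and $\eps>0$. Let $\mathbf u_1,\dots,\mathbf u_N$ be orthonormal eigenvectors of $\mathbf H$, and let $\mathcal I=\{i:|\lambda_i-E|\le\eta\}$, where $\eta>0$ is fixed and sufficiently small. With probability tending to one, there is a set $\mathcal S$ of at most $\eps N$ coordinates such that
\[
\frac1{|\mathcal I|}\sum_{i\in\mathcal I}\sum_{j\notin\mathcal S}\mathbf u_i(j)^2\le\eps .
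\]
\end{thm}

Let us make two comments. First, Theorem \ref{t:main} contains Theorems 2.4 and 2.5 of \cite{ALY}. It removes the exceptional set of $\alpha$, replaces $c(\alpha)$ by the mobility edge, and covers all energies for $\alpha=1$. Second, Sections \ref{s:unique}--\ref{s:edge} use only the symmetry of $\mathfrak z$ and \eqref{tail}. The rest of Definition \ref{d:levy} is imposed so that we may quote \cite{ALY}.

\section{Proofs of Delocalization and Bulk Universality}\label{s:main}

\subsection{The Limiting Resolvent}

Let $\{\xi_k\}$ be a Poisson process on $(0,\infty)$ with intensity $a\xi^{-a-1}d\xi$. If $w,w_1,w_2,\dots$ are i.i.d., independent of this process, and $\E|w|^a<\infty$, then $\sum_k\xi_kw_k$ converges absolutely. If also $\Re w\ge0$, then
\begin{equation}\label{laplace}
\E\exp\Big(-\sum_k\xi_kw_k\Big)=\exp\big(-\Gamma(1-a)\,\E w^a\big).
\end{equation}
Thus, for $w\ge0$, the sum has the law of $(\E w^a)^{1/a}S$, where $S=\sum_k\xi_k$. The stable variable $S$ has a positive density on $(0,\infty)$, has all negative moments, and satisfies $\P[S>t]\le Ct^{-a}$.

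\begin{definition}
A \emph{solution at $z\in\overline\HH$} is a probability measure $\mu$ on the \emph{open} half plane $\HH$, with finite $a$-th moment, such that
\begin{equation}\label{rde}
R\overset{d}{=}-\frac1W,\qquad W=z+\sum_k\xi_kR_k,
\end{equation}
where $R,R_1,R_2,\dots$ are i.i.d.\ with law $\mu$. We set $q(\mu)=\E\min\{\Im R,1\}$.
\end{definition}

For $z\in\HH$, the entry $G_{11}(z)$ converges in law to a solution $\mu_z$, whose mean is $m_\alpha(z)$ \cite{BCC} (see also Lemma \ref{l:closure}). We write $q(z)=q(\mu_z)$.

\begin{thm}\label{t:rde}
The following statements hold.
\begin{enumerate}
\item There is at most one solution at each $z\in\overline\HH$.
\item The function $q$ extends continuously to $\overline\HH$. Let $\Delta=\{E\in\R:q(E)>0\}$. Then $\mu_z$ extends continuously, together with its moments, to $\HH\cup\Delta$, and $\mu_E$ is a solution at $E$ for $E\in\Delta$.
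\item We have $\Delta=(-E_\alpha,E_\alpha)$.
\end{enumerate}
\end{thm}

Parts (1) and (2) are proved in Section \ref{s:unique}. Part (3) follows from Section \ref{s:phase} and Theorem \ref{t:edge}.

\subsection{The Intermediate Local Law}

As in \cite[(3.1)]{ALY}, fix $\nu,\rho$ such that
\[
0<\rho<\nu<\tfrac12,\qquad \tfrac1{4-\alpha}<\nu<\tfrac1{4-2\alpha},\qquad \alpha\rho<(2-\alpha)\nu .
\]
Let $\mathbf X$ have entries $X_{ij}=H_{ij}\mathbf 1_{|H_{ij}|>N^{-\nu}}$. Set $\mathbf R(z)=(\mathbf X-z)^{-1}$ and $m_N=N^{-1}\Tr\mathbf R$. The next theorem is proved in Section \ref{s:local}.

\begin{thm}\label{t:local}
Let $K\subset\Delta$ be a compact interval, let $\delta\in(0,\frac12)$, and set $\mathcal D=\{z:E\in K,\ N^{\delta-1/2}\le\eta\le10\}$. There are constants $C,c>0$ and a sequence $\eps_N\to0$ such that, with probability at least $1-Ce^{-c(\log N)^2}$,
\[
\sup_{z\in\mathcal D}|m_N(z)-m_\alpha(z)|\le\eps_N,\qquad \sup_{z\in\mathcal D}\max_j|R_{jj}(z)|\le C(\log N)^{4/\alpha}.
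\]
\end{thm}

\subsection{Gaussian Perturbation and Comparison}

Let $\mathbf W$ be a GOE matrix independent of $\mathbf X$, and set
\[
t=\frac{N\,\E\big[H_{11}^2\mathbf 1_{|H_{11}|<N^{-\nu}}\big]}{\P[|H_{11}|<N^{-\rho}]},\qquad \mathbf V=\mathbf X+t^{1/2}\mathbf W,\qquad \mathbf T(z)=(\mathbf V-z)^{-1}.
\]
Then $t$ is of order $N^{-(2-\alpha)\nu}$, and $0<(2-\alpha)\nu<\frac12$. Hence $N^{2\delta-1/2}<t<N^{-3\delta}$ for small $\delta>0$ and large $N$. We quote two results.

\begin{prop}\label{p:dbm}
Fix $A>1$ and a small $\delta>0$. Let $\mathbf H_0$ be a deterministic symmetric matrix with $\|\mathbf H_0\|\le N^A$, and let $m_0(z)=N^{-1}\Tr(\mathbf H_0-z)^{-1}$. Suppose that
\[
A^{-1}\le\Im m_0(z)\le A,\qquad \max_j|(\mathbf H_0-z)^{-1}_{jj}|\le N^\delta
\]
whenever $|E-E_0|\le N^{-\delta}$ and $N^{\delta-1/2}\le\eta\le10$. Then the following hold, uniformly in $\mathbf H_0$.
\begin{enumerate}
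\item {\rm\cite[Proposition 3.9]{ALY}} For any $D$, with probability $1-O(N^{-D})$, all entries of $(\mathbf H_0+t^{1/2}\mathbf W-z)^{-1}$ are bounded by $N^{2\delta}$ for $|E-E_0|\le N^{-\delta}/2$ and $N^{\delta-1}\le\eta\le\frac12$.
\item {\rm\cite[Proposition 2.2]{BHY}} The Stieltjes transform $m_{\rm fc}$ of the free convolution, defined by $m_{\rm fc}(z)=m_0(z+tm_{\rm fc}(z))$, satisfies $\Im m_{\rm fc}(E_0)\ge C^{-1}$ and $|m_{\rm fc}(E_0)|\le C\log N$.
\item {\rm\cite[Theorem 2.2]{LSY}} The matrix $\mathbf H_0+t^{1/2}\mathbf W$ has GOE statistics at $E_0$ with density $\pi^{-1}\Im m_{\rm fc}(E_0)$.
\end{enumerate}
\end{prop}

\begin{prop}[\cite{ALY}]\label{p:compare}
Let $K$ be a compact interval. Suppose that, for all $\delta,D>0$,
\begin{equation}\label{Tbound}
\P\Big[\sup_{E\in K}\sup_{\eta\ge1/N}\max_{i,j}|T_{ij}(z)|\ge N^\delta\Big]=O(N^{-D}).
\end{equation}
Then \eqref{Tbound} also holds with $\mathbf G$ in place of $\mathbf T$. Moreover, $\mathcal C_F(\mathbf H,E,\varrho)-\mathcal C_F(\mathbf V,E,\varrho)\to0$ for all $F$, all $\varrho>0$, and all $E$ in the interior of $K$.
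\end{prop}

The first assertion is \cite[Proposition 3.17]{ALY}. The second is derived in \cite[Section 3.3.2]{ALY} from the first, the comparison theorem \cite[Theorem 3.15]{ALY}, and \cite[Theorem 6.4]{EYY}. These arguments place no restriction on $\alpha\in(0,2)$ or on $K$.

\subsection{Proofs of Theorem \ref{t:main} and Theorem \ref{t:loc}}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Theorem \ref{t:rde}, there are compact intervals $K',K''\subset\Delta$ such that $K$ lies in the interior of $K'$ and $K'$ lies in the interior of $K''$. Apply Theorem \ref{t:local} on $K''$. The function $\Im m_\alpha$ is continuous and positive on $\overline\HH$. Also, $\|\mathbf X\|\le N^A$ with probability $1-O(N^{-D})$ if $A=A(D)$ is large. So, outside an event of probability $O(N^{-D})$, the matrix $\mathbf H_0=\mathbf X$ satisfies the hypotheses of Proposition \ref{p:dbm} at every $E_0\in K'$.

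Part (1) of that proposition and a union bound control $\mathbf T$ for $E\in K'$ and $N^{\delta-1}\le\eta\le\frac12$. Dividing $\eta$ by a factor $M\ge1$ increases $\max\{1,\max_{i,j}|T_{ij}|\}$ by at most the factor $M$ \cite[Lemma 2.1]{BKY}, and $|T_{ij}|\le1/\eta$. Since $\delta$ is arbitrary, \eqref{Tbound} holds on $K'$ for $\mathbf T$, and hence for $\mathbf G$. A unit eigenvector with eigenvalue $E$ satisfies $\mathbf u(j)^2\le N^{-1}\Im G_{jj}(E+\ii/N)$. This proves the first statement.

Now fix $E\in K$. By part (2), the point $z'=E+tm_{\rm fc}(E)$ lies in the domain of Theorem \ref{t:local} and tends to $E$. Therefore
\[
\Im m_{\rm fc}(E)=\Im m_N(z')\to\pi\varrho_\alpha(E),
\]
uniformly on the above event. A change of the density by a factor $1+o(1)$ changes $F$ by at most $o(1)F_0$ for a fixed $F_0\in C_c^\infty$. The exceptional event contributes $O(N^{k-D})$ to $\mathcal C_F$. Thus part (3) shows that $\mathbf V$ has GOE statistics at $E$ with density $\varrho_\alpha(E)$. By Proposition \ref{p:compare}, so does $\mathbf H$.
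\end{proof}

\begin{proof}[Proof of Theorem \ref{t:loc}]
Let $\eps'=\min\{1,\eps\varrho_\alpha(E)/2\}$ and $\mathcal S=\{j:\Im G_{jj}(E+\ii\eta)>\eps'\}$. By Theorem \ref{t:rde}, $q(E)=0$, so $q(E+\ii\eta)<\eps\eps'$ for small $\eta$. The average of $\min\{\Im G_{jj},1\}$ over $j$ converges in probability to $q(E+\ii\eta)$, by \eqref{conc} below. Hence, for small $\eta$ and with probability tending to one, we have $|\mathcal S|\le\eps N$ and $|\mathcal I|\ge N\eta\varrho_\alpha(E)$. To conclude, sum the bound $\sum_{i\in\mathcal I}\mathbf u_i(j)^2\le2\eta\Im G_{jj}(E+\ii\eta)$ over $j\notin\mathcal S$.
\end{proof}

\section{Uniqueness for the Limiting Resolvent}\label{s:unique}

For a solution $\mu$, set $b(\mu)=\E(\Im R)^a\ge q(\mu)$. By \eqref{laplace} and \eqref{rde},
\begin{equation}\label{imW}
\Im W\overset d=\eta+b(\mu)^{1/a}S,\qquad |{-1/W}|\le1/\Im W .
\end{equation}
So all moments of $|R|$ and of $1/\Im W$ are finite. They are bounded in terms of any positive lower bound on $\max\{q(\mu),\eta\}$.

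\subsection{Uniqueness}

\begin{proof}[Proof of Theorem \ref{t:rde}(1)]
Let $\mu,\mu'$ be solutions at $z$. Their couplings form a convex, weakly compact set. Given a coupling, sample i.i.d.\ pairs $(R_k,R_k')$ from it, and form $W,W'$ as in \eqref{rde} using the same $\xi_k$. The law of $(-1/W,-1/W')$ is again a coupling. It depends continuously on the first one, by \eqref{laplace} and the finite moments of the fixed marginals. The Schauder--Tychonoff theorem gives a fixed point of this map, which we use from now on. Write
\begin{gather*}
w_k=\xi_kR_k,\qquad w_k'=\xi_kR'_k,\qquad d_k=w_k-w_k',\qquad g_k=(\Im w_k\Im w'_k)^{1/2},\\
\mathfrak d(v,v')=\frac{|v-v'|}{(\Im v\Im v')^{1/2}},\qquad \mathfrak d_k=\mathfrak d(R_k,R'_k)=\frac{|d_k|}{g_k}.
\end{gather*}
The function $\mathfrak d$ is invariant under $v\mapsto-1/v$, so $\mathfrak d(W,W')$ has the law of $\mathfrak d_1$.

\emph{Step 1: all moments of $\mathfrak d_1$ are finite.} Let $f(x)=\P[\mathfrak d_1>x]$ and $V=(\Im W\Im W')^{1/2}\ge\sum_kg_k$. We have
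\[
|W-W'|\le\frac{xV}2+\sum_{k:\,\mathfrak d_k>x/2}|d_k|.
\]
So $\mathfrak d(W,W')>x$ implies that $V<x^{-1/2}$ or that the last sum exceeds $x^{1/2}/2$. The first event has probability $O(x^{-n})$ for every $n$. By \eqref{laplace} and H\"older's inequality, for any $\eps>0$ the second has probability at most
\[
Cx^{-a/2}\,\E\big[|R_1-R_1'|^a;\ \mathfrak d_1>x/2\big]\le C_\eps x^{-a/2}f(x/2)^{1-\eps}.
\]
Thus $f(x)=O(x^{-n})$ implies $f(x)=O(x^{-n-a/4})$. Iterating from $n=0$ proves the claim.

\emph{Step 2: reversal.} Define
\[
I_1=\E\sum_k\frac{|d_k|\big(\Im(W-w_k)\Im(W'-w_k')\big)^{1/2}}{|WW'|},\qquad
I_2=\E\sum_k\frac{g_k\big|\sum_{j\ne k}d_j\big|}{|WW'|}.
\]
We apply the Mecke formula \cite[Theorem 4.1]{LP}. Call the marks of the added point $(R_1,R_1')$. They are independent of $(W,W')$, and we set $(R_2,R_2')=(-1/W,-1/W')$. This gives, for $i\in\{1,2\}$,
\[
I_i=\int_0^\infty\E\big[\mathfrak d_i\,(TT')^{1/2}\big]\,a\xi^{-a-1}d\xi,\qquad
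T=\frac{\xi\Im R_1\Im W}{|W+\xi R_1|^2}=\frac{\xi\Im R_1\Im R_2}{|1-\xi R_1R_2|^2},
\]
where $T'$ is defined in the same way from the primed variables. The pairs $(R_1,R_1')$ and $(R_2,R_2')$ are i.i.d., and $T,T'$ are symmetric in them. Hence $I_1=I_2$.

Since $|W+\xi R_1|\ge\Im W+\xi\Im R_1$, we have $\int T\xi^{-a-1}d\xi\le C(\Im R_1/\Im W)^a$, and likewise for $T'$. So $I_1<\infty$ by Step 1 and \eqref{imW}.

\emph{Step 3: the equality case.} The Cauchy--Schwarz and triangle inequalities give
\[
I_1\ge\E\Big[|WW'|^{-1}\sum_{j\ne k}|d_j|g_k\Big]\ge I_2,
\]
where the sum runs over ordered pairs. Equality must hold. So, almost surely, $|\sum_{j\ne k}d_j|=\sum_{j\ne k}|d_j|$ for every $k$, and all nonzero $d_j$ have the same argument.

Suppose that $\P[R_1\ne R_1']>0$. Since the marks are i.i.d., there is a deterministic $\theta$ such that $R_1-R_1'\in e^{\ii\theta}[0,\infty)$ almost surely, and then $W-W'\in e^{\ii\theta}(0,\infty)$. But $R_2-R_2'=R_2R_2'(W-W')$ has the law of $R_1-R_1'$. It follows that $R_2R_2'\in(0,\infty)$, which is impossible for two points of $\HH$. Hence $\mu=\mu'$.
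\end{proof}

\subsection{Boundary Values}

For a function on $\HH$, its \emph{cluster set} at $E\in\R$ is the set of its subsequential limits as $z\to E$. If the function is continuous and bounded, this set is a decreasing intersection of compact connected sets, and so is connected.

\begin{proof}[Proof of Theorem \ref{t:rde}(2)]
Let $\mu_n$ be solutions at $z_n\to z$ with $\max\{q(\mu_n),\Im z_n\}\ge\eps>0$. By \eqref{imW} their moments are bounded, so a subsequence converges together with its moments. Couple the variables $R^n\sim\mu_n$ and their limit $R$ so that $\E|R^n-R|^a\to0$. By \eqref{laplace}, the corresponding $W^n$ converge in probability to $W$. Moreover, $\Im W>0$ almost surely, because $\Im z\ge\eps$ or $\E\min\{\Im R,1\}\ge\eps$. So the limit is a solution at $z$.

By uniqueness, $\mu_z$ is therefore continuous on $\HH$, and the cluster set of $q$ at $E$ contains at most one positive number. Being connected, this set is a single point. Thus $q$ extends continuously to $\overline\HH$, and the remaining claims follow from the previous paragraph.
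\end{proof}

By \eqref{laplace} and the identity $v^{-s}=\Gamma(s)^{-1}\int_0^\infty k^{s-1}e^{-kv}dk$, the variable $R\sim\mu_z$ satisfies
\begin{equation}\label{moments}
y(z)=\E(-\ii R)^a,\qquad \E(-\ii R)^s=\varphi_{s,z}(y(z))\quad(s>0).
\end{equation}
Continuity of $y$ away from $0$ was shown in \cite{BDG}. We include a proof of what we need.

\begin{lem}\label{l:y}
The functions $y$ and $m_\alpha$ extend continuously to $\overline\HH$, with $y(E)\ne0$ and $|\arg y(E)|<\pi a/2$. The function
\[
p_E(x)=\frac1\pi\Re\int_0^\infty e^{\ii k(E-x)-\Gamma(1-a)k^ay(E)}dk
\]
is a bounded, continuous, strictly positive probability density, and $\varrho_\alpha(E)=p_E(0)$. For $s\in(0,1)$, the $s$-th absolute moment of $\mu_z$ is bounded on bounded subsets of $\HH$.
\end{lem}

\begin{proof}
For $s<1$ we have $\Re(-\ii R)^s\ge\cos(\pi s/2)|R|^s$. So $|y|\le C\Re y$, while \eqref{moments} gives $|y|\le C/\Re y$. Hence $y$ is bounded. If $y(z_n)\to0$ along a bounded sequence, then $\E|R|^a\to0$. Then $W-z_n\to0$ in probability, which contradicts $|R|\overset d=1/|W|$. Thus $\Re y$ is bounded below on bounded sets, and the moment bound follows from \eqref{moments}.

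The cluster set of $y$ at $E$ lies in the zero set of the nonzero analytic function $w-\varphi_{a,E}(w)$ on $\{\Re w>0\}$. So it is a point. This gives the extensions, and the formula $\varrho_\alpha(E)=p_E(0)$.

Write $y(E)=Ae^{-\ii\pi a/2}+Be^{\ii\pi a/2}$, where $A,B\ge0$ are not both zero. Then $p_E$ is the density of $u=E+A^{1/a}S-B^{1/a}S'$, where $S'$ is an independent copy of $S$. The equation $y=\varphi_{a,E}(y)=\E(-\ii u)^{-a}$ reads
\[
A=\E[|u|^{-a};u<0],\qquad B=\E[|u|^{-a};u>0].
\]
If $A>0$, then $\P[u>0]>0$, so $B>0$; the converse is similar. Thus $A,B>0$, which gives the bound on $\arg y(E)$ and the positivity of $p_E$.
\end{proof}

\section{The Intermediate Local Law}\label{s:local}

In this section we prove Theorem \ref{t:local}. Throughout, $\eta\ge N^{\delta-1/2}$ and $N$ is large. Set $q_N(z)=\E\min\{\Im R_{11}(z),1\}$. Let $\mathbf R^{(1)}$ be the resolvent of the minor of $\mathbf X$ obtained by deleting the first row and column, and let $x_j=X_{1j}$. The Schur complement formula and the Ward identity give
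\begin{equation}\label{schur}
-\frac1{R_{11}}=z-X_{11}+\sum_{j,k\ge2}x_jR^{(1)}_{jk}x_k,\qquad
\sum_{j\ge2}|R_{jj}-R^{(1)}_{jj}|=\sum_{j\ge2}\frac{|R_{1j}|^2}{|R_{11}|}\le\frac1\eta .
\end{equation}
For any $1$-Lipschitz function $f$, we have by \cite[Lemma C.3]{BG13} that
\begin{equation}\label{conc}
\P\Big[\Big|\frac1N\sum_jf(R_{jj})-\E f(R_{11})\Big|\ge\theta\Big]\le Ce^{-cN\eta^2\theta^2}.
\end{equation}
The same bound holds for $\mathbf G$.

\subsection{A Small Ball Estimate}

\begin{lem}\label{l:smallball}
Suppose that $q_N(z)\ge\eps$. There is a constant $C=C(\eps)$ such that, for all integers $1\le n\le\lceil(\log N)^2\rceil$,
\[
\P\big[|R_{11}(z)|>Cn^{2/\alpha}\big]\le(3/4)^n+e^{-N^\delta}.
\]
In particular, $\E|R_{11}(z)|^2$ is bounded uniformly in $N$.
\end{lem}

\begin{proof}
Let $\mathbf B=\Im\mathbf R^{(1)}$, so that $0\le\mathbf B\le\eta^{-1}$, and let $\mathbf v_j=\mathbf B^{1/2}\mathbf e_j$. By \eqref{schur},
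\[
|R_{11}|\le\Big\|\sum_jx_j\mathbf v_j\Big\|^{-2}.
\]
By \eqref{schur} and \eqref{conc}, with probability at least $1-e^{-N^\delta}$ the set $\mathcal J=\{j:\|\mathbf v_j\|^2\ge\eps/4\}$ has at least $\eps N/4$ elements. Condition on such a minor, and split $\mathcal J$ into $n$ blocks of size at least $\eps N/(8n)$.

Let $\mathcal V$ be a subspace of dimension at most $n$, with orthogonal projection $\mathbf P$. Call $j\in\mathcal J$ \emph{admissible} if $\operatorname{dist}(\mathbf v_j,\mathcal V)^2\ge\eps/8$. Since $\sum_j\|\mathbf P\mathbf v_j\|^2=\Tr\mathbf P\mathbf B\le n/\eta$, at most $8n/(\eps\eta)$ indices in $\mathcal J$ are not admissible. So every block contains at least $\eps N/(16n)$ admissible indices.

Set $\tau=(\eps/(32n))^{1/\alpha}$, which exceeds $N^{-\nu}$. By \eqref{tail}, $\P[|x_j|\ge\tau]\ge16n/(\eps N)$. Reveal the moduli $|x_j|$ one block at a time. At each stage, let $\mathcal V$ be the span of the previously selected $\mathbf v_j$, and select one admissible index of the block with $|x_j|\ge\tau$, if there is one. Each stage succeeds with conditional probability at least $\frac12$. So the number $n'$ of selected indices satisfies $\E2^{-n'}\le(3/4)^n$.

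Now condition on all the moduli and on the signs of the unselected $x_j$. The remaining $n'$ signs are independent and uniform. Two different choices of them give vectors $\sum_jx_j\mathbf v_j$ at distance at least $2\tau(\eps/8)^{1/2}$. Indeed, take the last selected index at which the choices differ, and project away from the earlier selected vectors. So at most one of the $2^{n'}$ choices gives a vector of norm less than $\tau(\eps/8)^{1/2}$. This proves the tail bound. The moment bound follows from it and $|R_{11}|\le N^{1/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{t:local}}

\begin{lem}\label{l:closure}
Suppose that, along a subsequence of integers $N$, we have $z_N\to z\in\overline\HH$ and $\max\{q_N(z_N),\Im z_N\}\ge\eps>0$. Then $R_{11}(z_N)$ converges in law, and with its mean, to a solution at $z$.
\end{lem}

\begin{proof}
The second moments of $R_{11}(z_N)$ are bounded, by Lemma \ref{l:smallball} or by $|R_{11}|\le1/\eta$. By uniqueness, it suffices to show that any subsequential limit $\mu$ is a solution. By \eqref{schur} and \eqref{conc}, the empirical measure of the $R^{(1)}_{jj}$ converges weakly to $\mu$ in probability. We examine the terms in \eqref{schur}.

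The term $X_{11}$ tends to $0$ in probability. The event $\max_j|x_j|\le\Lambda$ has probability at least $1-C\Lambda^{-\alpha}$. After truncating the $x_j$ at $\Lambda$, their symmetry shows that the sum over $j\ne k$ has second moment at most
\[
C\Big(\frac{\Lambda^{2-\alpha}}N\Big)^2\,\E\sum_{j,k}|R^{(1)}_{jk}|^2\le\frac{C\Lambda^{4-2\alpha}}{N\eta^2}\to0 .
\]
So this sum also tends to $0$ in probability.

For $\kappa>0$, the diagonal terms with $x_j^2\le\kappa$ have total expected modulus at most $C\kappa^{1-a}$. Given the minor, the pairs $(x_j^2,R^{(1)}_{jj})$ are independent. By \eqref{tail}, those with $x_j^2>\kappa$ converge to a Poisson process with intensity $\mathbf 1_{\xi>\kappa}\,a\xi^{-a-1}d\xi\otimes\mu$. Letting $\kappa\to0$, we find that $-1/R_{11}$ converges in law to the variable $W$ built from $\mu$ in \eqref{rde}. Since $q(\mu)\ge\eps$ or $\Im z\ge\eps$, we have $\Im W>0$ almost surely. Thus $\mu$ is a solution.
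\end{proof}

\begin{proof}[Proof of Theorem \ref{t:local}]
Let $2\eps>0$ be the minimum of $q$ on the rectangle $\mathcal Q=K+\ii[0,10]$. We claim that $q_N>\eps$ on $\mathcal D$ for large $N$. By Lemma \ref{l:closure}, this holds on the top side $\eta=10$. If the claim failed for infinitely many $N$, the continuity of $q_N$ would give points $z_N\in\mathcal D$ with $q_N(z_N)=\eps$. A subsequence converges to some $z\in\mathcal Q$, and Lemma \ref{l:closure} produces a solution $\mu$ at $z$ with $q(\mu)=\eps$. But the only solution at $z$ is $\mu_z$, and $q(\mu_z)\ge2\eps$. This proves the claim.

Lemma \ref{l:closure} now applies to every convergent sequence $z_N\in\mathcal D$. As $m_\alpha$ is continuous, it follows that $\sup_{\mathcal D}|\E R_{11}-m_\alpha|\to0$. Apply \eqref{conc} with $\theta=N^{-\delta/2}$, and Lemma \ref{l:smallball} with $n=\lceil(\log N)^2\rceil$, to all indices $j$ and all points of an $N^{-2}$-net of $\mathcal D$. The theorem follows from a union bound, since the entries of $\mathbf R$ are $N$-Lipschitz on $\mathcal D$.
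\end{proof}

\section{Identification of the Delocalized Phase}\label{s:phase}

In this section we show that $\Delta=\R$ for $\alpha\ge1$, and that $\Delta=\{E:\lambda(E,\alpha)>1\}$ for $\alpha<1$. Fix $E$ and write $p=p_E$. For signs $\sigma,\sigma'\in\{+,-\}$, define
\[
k_{\sigma\sigma'}(r,r')=a(rr')^{-a-1/2}p(-\sigma r-\sigma'r'),\qquad M_{\sigma\sigma'}=\int_0^\infty\!\!\int_0^\infty k_{\sigma\sigma'}(r,r')\,dr\,dr'.
\]

\begin{lem}\label{l:M}
If $\alpha\ge1$, all entries of the symmetric matrix $M$ are infinite. If $\alpha<1$, they are finite and positive, and the largest eigenvalue of $M$ is $\lambda(E,\alpha)$.
\end{lem}

\begin{proof}
The first claim holds because $p$ is continuous and $p(0)>0$. For $\alpha<1$, set $n_\pm=\int_0^\infty x^{-\alpha}p(\pm x)dx$. Then $\ell=\pi^{-1}\Gamma(\alpha)(e^{\ii\pi a}n_++e^{-\ii\pi a}n_-)$. Integrate with $\sigma r+\sigma'r'$ held fixed. This produces the beta integral $B(\frac12-a,\frac12-a)$ if $\sigma=\sigma'$, and $B(\frac12-a,\alpha)$ otherwise. By the reflection formula,
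\[
M=\frac{K_\alpha\Gamma(\alpha)\cos(\pi a)}{\pi}\begin{pmatrix}2t_\alpha n_-&n_++n_-\\ n_++n_-&2t_\alpha n_+\end{pmatrix}.
\]
Thus $\Tr M=2t_\alpha K_\alpha\Re\ell$ and $\det M=-K_\alpha^2(1-t_\alpha^2)|\ell|^2$, which gives \eqref{lambda}.
\end{proof}

\subsection{The Localized Phase}

\begin{prop}\label{p:loc}
If $q(E)=0$, then $\alpha<1$ and $\lambda(E,\alpha)\le1$.
\end{prop}

\begin{proof}
\emph{Step 1: linearization.} Let $z_n=E+\ii/n$, and let $R^n,W^n$ be as in \eqref{rde} for $\mu_{z_n}$. Then $\Im R^n\to0$ in probability. By the moment bound in Lemma \ref{l:y}, the variables $|R^n|^a$ are uniformly integrable. So
\[
\kappa_n=n^{-1}+b(\mu_{z_n})^{1/a}\to0,
\]
and along a subsequence $R^n$ converges in law to a real variable $X$ with $\E(-\ii X)^a=y(E)$. Consequently, $\Re W^n$ converges in law to $u=E+\sum_k\xi_kX_k$, which has density $p$.

By \eqref{imW}, $\Im W^n/\kappa_n$ has the law of a convex combination of $1$ and $S$. So we may assume that $(\Re W^n,\Im W^n/\kappa_n)$ converges in law to a pair $(u,V)$ with $0<V<\infty$. Then $(\Re R^n,\Im R^n/\kappa_n)$ converges in law to a pair $(X,Y)$ with $0<Y<\infty$. Taking a joint limit with the variables $\xi_k$ and $R^n_k$, we obtain
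\begin{equation}\label{linear}
(X,Y)\overset d=\Big(-\frac1u,\frac V{u^2}\Big),\qquad u=E+\sum_k\xi_kX_k,\qquad V\ge\sum_k\xi_kY_k,
\end{equation}
where the $(X_k,Y_k)$ are i.i.d.\ copies of $(X,Y)$, independent of the $\xi_k$. For $s>0$, define
\[
T_\sigma(s)=\E\big[|X|^a;\ \sigma X>0,\ Y>s|X|\big]=\E\big[|u|^{-a};\ \sigma u<0,\ V>s|u|\big].
\]
Then $T_\sigma(s)\to0$ as $s\to\infty$. Also $T_\sigma(s)>0$ for every $s$. To see this, split the Poisson points into two halves by fair coin tosses. One half bounds $V$ below by a positive quantity. The other half contributes to $u$ an independent stable variable with a positive density on $\R$.

\emph{Step 2: a supersolution.} The triples $(\sigma',r',v)=(\operatorname{sgn}X_k,\,\xi_k|X_k|,\,Y_k/|X_k|)$ form a Poisson process. Its intensity for the sign $\sigma'$, the element $dr'$, and the range $v>s'$ is $a(r')^{-a-1}T_{\sigma'}(s')\,dr'$.

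Fix $\Lambda>1$ and $\eps>0$. Call a point \emph{marked} if $r'\in[\Lambda^{-1},\Lambda]$ and $v>s/\Lambda^2$. The expected number $\mathfrak m$ of marked points tends to $0$ as $s\to\infty$. Let $p'$ be the density of $u$ with the marked points omitted; this variable is independent of the marked points. Conditioning on whether a marked point exists gives
\[
e^{-\mathfrak m}p'\le p\le e^{-\mathfrak m}p'+(1-e^{-\mathfrak m})\|p'\|_\infty .
\]
Hence $e^{-\mathfrak m}p'\ge p-(e^{\mathfrak m}-1)\|p\|_\infty$. For large $s$, this is at least $(1-\eps)p$ on $[-2\Lambda,2\Lambda]$.

In the second formula for $T_\sigma(s)$, restrict to the event that $r=|u|\in[\Lambda^{-1},\Lambda]$, that there is exactly one marked point, and that this point satisfies $r'v>sr$. For large $s$, we obtain
\[
T_\sigma(s)\ge(1-\eps)\sum_{\sigma'}\iint_{[\Lambda^{-1},\Lambda]^2}a\,r^{-a}(r')^{-a-1}p(-\sigma r-\sigma'r')\,T_{\sigma'}(sr/r')\,dr\,dr'.
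\]
Set $f_\sigma(\tau)=e^{\tau/2}T_\sigma(e^\tau)>0$. Then there is $\tau_0$ such that, for $\tau\ge\tau_0$,
\begin{equation}\label{super}
f_\sigma(\tau)\ge(1-\eps)\sum_{\sigma'}\iint_{[\Lambda^{-1},\Lambda]^2}k_{\sigma\sigma'}(r,r')f_{\sigma'}(\tau')\,dr\,dr',\qquad\tau'=\tau+\log\frac r{r'}.
\end{equation}

\emph{Step 3: symmetrization.} Let $c_+,c_->0$ and $h>2\log\Lambda$. Multiply \eqref{super} by $c_\sigma^2/f_\sigma(\tau)$, sum over $\sigma$, and integrate over $\tau\in[\tau_0,\tau_0+h]$. On the right, discard the part where $\tau'$ leaves this interval. The remaining measure is invariant under the exchange $(\sigma,r,\tau)\leftrightarrow(\sigma',r',\tau')$. Moreover,
\[
c_\sigma^2\frac{f_{\sigma'}(\tau')}{f_\sigma(\tau)}+c_{\sigma'}^2\frac{f_\sigma(\tau)}{f_{\sigma'}(\tau')}\ge2c_\sigma c_{\sigma'}.
\]
Therefore
\[
h(c_+^2+c_-^2)\ge(1-\eps)(h-2\log\Lambda)\sum_{\sigma,\sigma'}c_\sigma c_{\sigma'}\iint_{[\Lambda^{-1},\Lambda]^2}k_{\sigma\sigma'}(r,r')\,dr\,dr'.
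\]
Let $h\to\infty$, then $\eps\to0$, and then $\Lambda\to\infty$. We find $\langle c,Mc\rangle\le|c|^2$ for every positive vector $c$. The proposition follows from Lemma \ref{l:M} and the Perron--Frobenius theorem.
\end{proof}

\subsection{The Delocalized Phase}

\begin{prop}\label{p:deloc}
If $\alpha<1$ and $q(E)>0$, then $\lambda(E,\alpha)>1$.
\end{prop}

\begin{proof}
For $w\in\HH$, let $P_w(x)=\pi^{-1}\Im w/|x-w|^2$ be the Poisson kernel, so that $P_w*P_{w'}=P_{w+w'}$. In the identity
\[
(x^2+h^2)^{-1/2}=\frac2\pi\int_0^\infty\frac{d\beta}{x^2+h^2+\beta^2},
\]
substitute $h^2+\beta^2=(h+v)^2$. This gives
\[
P_w^{1/2}=\frac2{\sqrt\pi}\int_0^\infty P_{w+\ii v}\Big(\frac{\Im w}{v+2\Im w}\Big)^{1/2}\frac{dv}{\sqrt v}.
\]
Let $R,W$ be as in \eqref{rde} for $\mu_E$, and set $w_k=\xi_kR_k$, so that $\Im W=\sum_k\Im w_k$. The function $h\mapsto(h/(v+2h))^{1/2}$ is strictly concave and vanishes at $0$, so it is strictly subadditive. Hence, at every point of $\R$,
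\begin{equation}\label{subadd}
P_W^{1/2}<\sum_kP_{w_k}^{1/2}*P_{W-w_k}.
\end{equation}

Define
\[
A_\sigma=\E\int_0^\infty P_R(\sigma x)^{1/2}x^{a-1/2}dx=\E\int_0^\infty P_W(-\sigma r)^{1/2}r^{-a-1/2}dr,
\]
where the second form comes from $x=1/r$. The first integral is homogeneous of degree $a$ in $R$, and it is bounded for $|R|=1$ because $a<\frac12$. So $0<A_\sigma<\infty$. By scaling,
\[
\int_0^\infty\E\big[P_{\xi R}(\sigma'r')^{1/2}\big]\,a\xi^{-a-1}d\xi=a(r')^{-a-1/2}A_{\sigma'}.
\]
Moreover, $\E P_W=p$, since the Fourier transform of $\E P_W$ at $k>0$ is $\E e^{\ii kW}=e^{\ii kE-\Gamma(1-a)k^ay(E)}$.

Evaluate \eqref{subadd} at $-\sigma r$, integrate against $r^{-a-1/2}dr$, and take expectations using the Mecke formula. The result is
\[
A_\sigma<\sum_{\sigma'}M_{\sigma\sigma'}A_{\sigma'}.
\]
Thus $\langle A,MA\rangle>|A|^2$, and Lemma \ref{l:M} completes the proof.
\end{proof}

\section{Uniqueness of the Mobility Edge}\label{s:edge}

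In this section we prove Theorem \ref{t:edge}, so $a\in(0,\frac12)$. By \eqref{lambda}, the main task is to show that $\Re\ell$ and $|\ell|$ decrease in $E>0$. We do so by controlling the arguments of certain Laplace transforms.

\subsection{A Family of Laplace Transforms}

Let $\gamma_p$ be a gamma random variable of shape $p>0$. Define
\begin{equation}\label{Z}
Z_p(s)=\int_0^\infty k^{p-1}e^{-sk-k^a}dk=\Gamma(p)s^{-p}\Psi_p(s^{-a}),\qquad\Psi_p(x)=\E e^{-x\gamma_p^a}.
\end{equation}
Since $\Psi_p$ is entire, $Z_p$ continues analytically to $\mathbb C\setminus(-\infty,0]$. The next lemma is in the spirit of Bondesson's theorem that hyperbolically completely monotone densities are generalized gamma convolutions \cite{Bon}.

\begin{lem}\label{l:Z}
The function $Z_p$ has no zeros in $\HH$. Let $\Theta_p$ be the continuous branch of $-\arg Z_p$ that vanishes on $(0,\infty)$, and let $s\in\HH$ have argument $\vartheta$.
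\begin{enumerate}
\item If $0<p-p'\le1$, then $0<\Theta_p(s)-\Theta_{p'}(s)\le(p-p')\vartheta$.
\item There is a positive measure $U_p$ on $(0,\infty)$, of total mass $p$, such that
\[
\Theta_p(s)=\int\arg(t+s)\,U_p(dt),\qquad\frac{aZ_{p+a}(s)}{Z_p(s)}=p-\frac{sZ_{p+1}(s)}{Z_p(s)}=\int\frac{t}{t+s}\,U_p(dt).
\]
In particular, $c\mapsto\Theta_p(cs)$ increases from $0$ to $p\vartheta$ on $(0,\infty)$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $k^a=C\int_0^\infty\log(1+kt)\,t^{-a-1}dt$, we have
\[
k^a+k'^a=C\int_0^\infty\log\big(1+(k+k')t+kk't^2\big)\,t^{-a-1}dt .
\]
Each power $(1+x_1t+x_2t^2)^{-\theta}$ with $\theta>0$ is the Laplace transform in $(x_1,x_2)$ of a nonnegative random vector. Taking products and limits, we obtain random variables $A,B\ge0$ such that $e^{-k^a-k'^a}=\E e^{-A(k+k')-Bkk'}$. For $s,s'>0$, it follows that
\[
Z_p(s)Z_{p'}(s')=\Gamma(p)\Gamma(p')\,\E\Big[(s+A)^{-p}(s'+A)^{-p'}\Big(1+\frac{B\gamma_{p'}}{(s+A)(s'+A)}\Big)^{-p}\Big],
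\]
where $\gamma_{p'}$ is independent of $(A,B)$. Both sides are analytic on $\{\Re s,\Re s'>0\}$ and on the overlapping region $\{s,\overline{s'}\in\HH\}$. So we may take $s'=\bar s$. Then $Z_p(s)\overline{Z_{p'}(s)}$ is a positive mixture of the numbers $(s+A)^{p'-p}$. The case $p=p'$ shows that $Z_p(s)\ne0$. Since $0<\arg(s+A)\le\vartheta$, we also obtain (1).

By (1), the function $Z_{p+1}/Z_p=-(\log Z_p)'$ maps $\HH$ to the lower half plane. It is positive on $(0,\infty)$, bounded at $0+$, and asymptotic to $p/s$ at $+\infty$. It is therefore a Stieltjes function $\int(t+s)^{-1}U_p(dt)$, with $U_p$ as stated \cite[Corollary 7.4]{SSV}. Integrating gives the formula for $\Theta_p$. Integration by parts in \eqref{Z} gives $pZ_p=sZ_{p+1}+aZ_{p+a}$, which completes the proof of (2).
\end{proof}

We will also use the law of sines in the form
\begin{equation}\label{sines}
\frac t{|t+s|}=\frac{\sin(\vartheta-\arg(t+s))}{\sin\vartheta}.
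\end{equation}

\subsection{The Curve Traced by the Energy}

For $E>0$, set
\[
s=\ii E\big(\Gamma(1-a)\overline{y(E)}\big)^{-1/a},\qquad\vartheta=\arg s=\frac\pi2+\frac{\arg y(E)}a .
\]
By Lemma \ref{l:y}, $\vartheta\in(0,\pi)$. From now on, $Z_p$ and $\Theta_p$ are evaluated at this $s$ unless stated otherwise. Put
\[
L=\frac{Z_{2a}}{Z_a},\qquad\widetilde L=\frac{Z_{1+2a}}{Z_{1+a}}.
\]

\begin{lem}\label{l:curve}
We have $\Theta_a=a(2\vartheta-\pi)$, and so $\vartheta>\pi/2$. Moreover, $L=\pi\Gamma(1-a)\overline{\ell(E)}/\Gamma(a)$, $\;-\pi a<\arg L<0$, $\;|L|\le1$, and
\begin{equation}\label{ode}
E\frac{dL}{dE}=-2a\,\frac{1-L}{1+L}\,(\widetilde L-L).
\end{equation}
\end{lem}

\begin{proof}
Scaling and analytic continuation give
\[
\Gamma(p)\,\overline{\varphi_{p,E}(y)}=\big(\Gamma(1-a)\bar y\big)^{-p/a}Z_p(s).
\]
For $p=a$, this says that $Z_a=\Gamma(a)\Gamma(1-a)\bar y^2$, which yields the formula for $\Theta_a$. For $p=2a$, it yields the formula for $L$. The bound on $\arg L$ follows from Lemma \ref{l:Z}(1). By Lemma \ref{l:Z}(2), \eqref{sines}, and the concavity of the sine on $[0,\pi]$,
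\[
|L|\le\frac{\sin(\vartheta-\Theta_a/a)}{\sin\vartheta}=1 .
\]

Next, $s^{2a}Z_a(s)$ is a constant multiple of $E^{2a}$. Since $sZ_{1+a}/Z_a=a(1-L)$, the derivative of $\log(s^{2a}Z_a(s))$ with respect to $\log s$ is $a(1+L)\ne0$. So the continuous function $s(E)$ is differentiable, and $d\log s/d\log E=2/(1+L)$. Finally,
\[
s\frac{dL}{ds}=-\frac{sZ_{1+a}}{Z_a}(\widetilde L-L)=-a(1-L)(\widetilde L-L),
\]
which gives \eqref{ode}.
\end{proof}

For the rest of the section, $p=1+3a$ and $c_0=2^{1-1/a}$.

\begin{lem}\label{l:range}
For every $E>0$, we have $\Theta_p(s)-\Theta_p(c_0s)<\pi$.
\end{lem}

\begin{proof}
\emph{Case 1: $\vartheta\le3\pi/4$.} By Lemma \ref{l:Z} and \eqref{sines},
\[
\frac{d\Theta_p(cs)}{d\log c}=-\Im\frac{aZ_{p+a}(cs)}{Z_p(cs)}\le\frac p{\sin\vartheta}\cdot a\vartheta .
\]
Since $(1+3a)(1-a)\le\frac43$, integrating over $c\in[c_0,1]$ gives
\[
\Theta_p(s)-\Theta_p(c_0s)\le\frac43\,(\log2)\,\frac{\vartheta}{\sin\vartheta}\le\pi\sqrt2\log2<\pi .
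\]

\emph{Case 2: $\vartheta>3\pi/4$.} Let $x=\bar s^{-a}=x_1+\ii x_2$, which has argument $a\vartheta<\pi/2$. By \eqref{Z}, for any $p'>0$,
\[
-\arg\Psi_{p'}(c^{-a}x)=p'\vartheta-\Theta_{p'}(cs).
\]
Thus $-\arg\Psi_{p'}$ increases from $0$ along the ray through $x$. Set
\[
\theta=-\arg\Psi_a(x)=a(\pi-\vartheta),\qquad\text{so that}\qquad\theta<\pi/8,\quad\arg x>3\theta .
\]
We will repeatedly use the inequality $\sin v\ge v-v^2/\pi$, valid for all real $v$.

We first bound $x_2$. The variable $\tau=\gamma_a^a$ has density proportional to $e^{-\tau^{1/a}}$. Let $\E_h$ denote expectation after tilting this density by $e^{-h\tau}$, and set $e(h)=\E_h\tau$. The tilted density is log-concave on $(0,\infty)$, so its variance is at most $e(h)^2$ \cite[Chapter 2]{BP}. Therefore $1/e(h)\le1/e(0)+h$.

For $x'=x_1'+\ii x_2'$ on the segment $(0,x]$, we have $\Im(e^{\ii\theta}\Psi_a(x'))\ge0$. Equivalently, $\E_{x_1'}\sin(x_2'\tau-\theta)\le0$. With $v=x_2'e(x_1')$, it follows that
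\[
v-\theta\le\frac{(v-\theta)^2+v^2}{\pi}.
\]
This fails for $v=6\theta/5$, because $\theta<\pi/8<5\pi/37$. Since $v\to0$ as $x'\to0$, continuity gives $x_2e(x_1)<6\theta/5$. Together with $x_1\le x_2\cot3\theta\le x_2(\frac1{3\theta}-\theta)$, this yields
\[
x_2<\frac{2\theta}{(1+2\theta^2)\,e(0)}<\frac{0.601}{e(0)}.
\]
Here $2e(0)=\Gamma(1+2a)/\Gamma(1+a)$. By concavity, $(\log\Gamma)'(1+h)\ge h-\gamma$ for $h\in[0,1]$, where $\gamma$ is Euler's constant. So $\log(2e(0))\ge\frac32a^2-\gamma a\ge-\gamma^2/6$. Thus $e(0)>0.472$ and $x_2<1.275$.

Now let $T=\gamma_p^a$, and let $x'$ lie on the segment $(0,2^{1-a}x]$. Tilting by $e^{-x_1'T}$ decreases the ratio $\E T^2/\E T$, which by Jensen's inequality satisfies
\[
\frac{\E T^2}{\E T}=\E\gamma_{p+a}^a\le(1+4a)^a .
\]
Also,
\[
x_2'(1+4a)^a\le2(\tfrac12+2a)^ax_2\le1.275\sqrt6<\pi .
\]
Hence
\[
-\Im\Psi_p(x')=\E\big[e^{-x_1'T}\sin(x_2'T)\big]\ge x_2'\,\E\big[e^{-x_1'T}T(1-x_2'T/\pi)\big]>0
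\]
on the whole segment. Since $c_0^{-a}=2^{1-a}$, we conclude that $p\vartheta-\Theta_p(c_0s)<\pi$. As $\Theta_p(s)\le p\vartheta$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{t:edge}}

\begin{proof}
Set $D=Z_{1+a}Z_{2a}$ and $\Phi=Z_{1+2a}Z_a-D$, so that $(\widetilde L-L)/L=\Phi/D$. For $p_1+p_2=p$, substitute $(k,k')=(re^t,re^{-t})$ in the product of two integrals \eqref{Z}. After analytic continuation in $s$, this gives
\[
Z_{p_1}Z_{p_2}=4\int_0^\infty\frac{\cosh((p_1-p_2)t)}{(2\cosh at)^{p/a}}\,Z_p(c(t)s)\,dt,\qquad c(t)=\frac{2\cosh t}{(2\cosh at)^{1/a}}.
\]
The function $c(t)$ increases from $c_0$ to $1$. Thus
\[
D=\int_0^\infty\zeta(t)\,dt,\qquad\Phi=\int_0^\infty h(t)\zeta(t)\,dt,\qquad h(t)=\frac{\cosh((1+a)t)}{\cosh((1-a)t)}-1,
\]
where $h$ is positive and increasing, and $-\arg\zeta(t)=\Theta_p(c(t)s)$. The latter increases through the interval $I=[\Theta_p(c_0s),\Theta_p(s)]$, whose length is less than $\pi$ by Lemma \ref{l:range}. So $D$ and $\Phi$ are nonzero, and $-\arg D$ and $-\arg\Phi$ have representatives $\Theta_D,\Theta_\Phi\in I$. Moreover,
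\[
\Im(\Phi\overline D)=\iint_{t>t'}\big(h(t)-h(t')\big)\Im\big(\zeta(t)\overline{\zeta(t')}\big)\,dt\,dt'\le0 .
\]
Hence $\omega=\Theta_\Phi-\Theta_D\ge0$.

The numbers $\Theta_D$ and $\Theta_{1+a}+\Theta_{2a}$ agree modulo $2\pi$. Both are at distance less than $\pi$ from $\Theta_p(s)$, the second by Lemma \ref{l:Z}. So they are equal. By Lemmas \ref{l:Z} and \ref{l:curve},
\begin{equation}\label{angle}
\omega+|\arg L|=\omega+\Theta_{2a}-\Theta_a\le\Theta_p-\Theta_{1+a}-\Theta_a\le2a\vartheta-a(2\vartheta-\pi)=\pi a<\frac\pi2 .
\end{equation}

Since $|L|\le1$ and $\Im L<0$, the number $f=(1-L)/(1+L)$ has argument in $(0,\pi/2]$. By \eqref{angle},
\begin{align*}
\arg\big(f(\widetilde L-L)\big)&=\arg f-\omega-|\arg L|\in(-\pi/2,\pi/2),\\
\arg\big(f(\widetilde L-L)/L\big)&=\arg f-\omega\in(-\pi/2,\pi/2].
\end{align*}
So \eqref{ode} shows that $\Re L$ is strictly decreasing and $|L|$ is nonincreasing in $E>0$. As $\Re L>0$, the function $\lambda$ in \eqref{lambda} is strictly decreasing. It is continuous by Lemma \ref{l:y}, and even because $y(-E)=\overline{y(E)}$.

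As $E\to\infty$, we have $|s|\to\infty$, since $y$ is bounded. Then $L=O(|s|^{-a})$ by \eqref{Z}, so $\lambda\to0$.

Finally, for $\eta>0$, choose $b>0$ with $b=\E(\eta+b^{1/a}S)^{-a}$. The law of $\ii/(\eta+b^{1/a}S)$ is a solution at $\ii\eta$. So $b(\mu_{\ii\eta})=y(\ii\eta)$, which tends to $y(0)\ne0$. By the uniform integrability from Lemma \ref{l:y}, this forces $q(0)>0$. Proposition \ref{p:deloc} now gives $\lambda(0,\alpha)>1$.
\end{proof}

Theorem \ref{t:edge} and Propositions \ref{p:loc} and \ref{p:deloc} together prove Theorem \ref{t:rde}(3).

\end{document}
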